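\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pd}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tD}{\widetilde D}
\newcommand{\eo}{\mathring e}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}
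\title{Nonlinear stability of vacuum bubbles\\with distributional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the thin-wall vacuum bubbles of Coleman and De Luccia with closed spatial sections, among them the Vilenkin--Ipser--Sikivie wall, are nonlinearly stable as distributional solutions of Einstein's equations. No symmetry is assumed and the tension need not be small. For all smooth compatible data near those of the bubble, the wall exists for all time, and its distortion and the Weyl curvature decay exponentially in a region reaching beyond its horizons. If both vacua have positive cosmological constant, the whole perturbed spacetime is future causally geodesically complete.
\end{abstract}

{\bfseries MSC2020 Classification: } 83C05, 35Q76, 35R35, 46T30

\section{Introduction}

Sources concentrated on a submanifold are a standard idealization in field theory. In general relativity they pose a basic difficulty, because curvature depends nonlinearly on the metric. Geroch and Traschen \cite{GT} singled out a class of metrics whose curvature is nevertheless a distribution. It admits sources on hypersurfaces, for which the field equations become Israel's junction conditions \cite{Israel}. Colombeau algebras reach further \cite{CVW}, and Nigsch's generalized sections give them a coordinate-free setting for pseudo-Riemannian geometry \cite{Nigsch,NV}. The two approaches are compared in \cite{SV}.

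These theories say what a solution with a concentrated source is. They leave open whether the known solutions, which are highly symmetric, survive a perturbation. A central test case is the \emph{vacuum bubble} of Coleman and De Luccia \cite{CDL}, in which two vacuum regions are separated by an expanding wall of constant tension. It is the standard model of the decay of a false vacuum, and the gravitating domain wall of Vilenkin \cite{Vil} and Ipser and Sikivie \cite{IS} belongs to the same family.

Thin shells have been studied at length in spherical symmetry (see, e.g., \cite{BGG,Smith}). Non-spherical perturbations of bubbles have been treated at the linear level, both for test walls \cite{GV} and with gravity \cite{KIF,TS}. Nonlinear results which are local in time exist for null shells \cite{LR} and for umbilic timelike boundaries \cite{FS}, which correspond to reflection-symmetric walls. Global results are available for weak solutions with torus symmetry \cite{LL} and, without symmetry, for smooth perturbations of de Sitter space \cite{Fr,Ri}. We know of no global result without symmetry for a spacetime containing a timelike thin shell.

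The aim of this article is to prove the nonlinear stability of vacuum bubbles (Theorem \ref{main}). There are three obstacles:
\begin{enumerate}[label=(\roman*)]
\item The wall is a free boundary. It is driven by boundary values of the Weyl tensor, which the energy of the gravitational field does not control.
\item The connection of the wall is determined by the same boundary values, so that a direct estimate loses a derivative.
\item Linear theory suggests that the Weyl tensor near the wall decays only like $e^{-t}$. The conformal method of \cite{Fr} requires $e^{-3t}$.
\end{enumerate}

We use the gauge and the boundary-adapted reduction of the Bianchi and Codazzi equations due to Friedrich and Nagy \cite{FN}; Section \ref{sec_red} is a version of their construction. For positive tension the flux of the Weyl tensor into the wall cancels exactly against the change of a positive energy carried by the wall, which disposes of (i). Covariant differentiation along the wall deals with (ii). For (iii) we show that the expansion damps the combined energy, and that the gauge variables obey a triangular damped system. The idea of localizing in space at a late time is taken from Ringstr\"om \cite{Ri}. Lacking a reference for the local theory we need, we develop it in Section \ref{sec_loc}.

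\section{Preliminaries}

The signature is $(-,+,+,+)$ and $\eta$ is the Minkowski matrix. Frame indices have the ranges $I,J,K,L\in\{0,1,2,3\}$, $a,b,c,d\in\{0,1,2\}$ and $A,B,C\in\{1,2\}$, while $i\in\{1,2\}$ is a coordinate index. We set $\epsilon_{0123}=1$ and $\epsilon_{abc}=\epsilon_{abc3}$. A bilinear expression with constant coefficients is denoted by $*$.

We consider spacetimes $M=M_-\cup M_+$ consisting of two time-oriented Lorentzian $4$-manifolds with a common timelike boundary $\Sigma$, the \emph{wall}. Fields on $M$ are called smooth if they are smooth up to $\Sigma$ on either side, and $[f]=f_+-f_-$ denotes the jump. Let $\gamma$ be the induced metric of $\Sigma$ and $K=\nabla e_3$ its second fundamental form, the unit normal $e_3$ pointing from $M_-$ to $M_+$. The field equations are
\begin{equation}\label{eq}
\mathrm{Ric}=3\lambda_\pm g\ \text{ on }M_\pm,\qquad [\gamma]=0,\qquad [K]=-\kappa\gamma .
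\end{equation}
Here $3\lambda_\pm$ are the cosmological constants and $\kappa/4\pi>0$ is the tension. In Gaussian coordinates at $\Sigma$ the metric is Lipschitz, hence in the Geroch--Traschen class, and \eqref{eq} says that $G+3\lambda g=-2\kappa\gamma\,\delta_\Sigma$ in the sense of distributions. Geodesics are understood in the sense of Filippov \cite{St}: on $\Sigma$, the connection may be any convex combination of its one-sided values.

Write $K=k\gamma+\phi$ with $\phi$ trace-free. By the Gauss equation the scalar curvature of $\gamma$ is $6\lambda+6k^2-\phi^{ab}\phi_{ab}$. Hence $k_\pm$ are the constants determined by $k_--k_+=\kappa$ and $[\lambda+k^2]=0$. We assume that $\lambda+k^2>0$ and rescale so that
\[ \lambda_\pm=1-k_\pm^2 . \]
The junction conditions then read $\tr K=3k$ and $[\gamma]=[\phi]=0$.

For auxiliary purposes we also admit $\kappa=0$ and $k_+=k_-$. In this case there is no wall and all fields are taken to be smooth across $\Sigma$. Sections \ref{sec_red}--\ref{sec_decay} apply to it unchanged.

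\begin{definition}
A \emph{slice} $S=S_-\cup S_+$ consists of spacelike hypersurfaces of $M_\pm$ which meet $\Sigma$ in the same surface. Its \emph{data} are the first and second fundamental forms of $S_\pm$ and the hyperbolic angles between $S_\pm$ and $\Sigma$. Data are called \emph{compatible} if they are induced by a smooth metric which satisfies \eqref{eq} to infinite order at all points of $S$.
\end{definition}

Compatibility amounts to the constraint equations and the usual corner conditions. It is necessary for the existence of a smooth solution. Spaces of data carry the $C^\infty$-topology.

\section{Review of the symmetric case}

With $\chi\in[-\pi/2,\pi/2]$ denoting the latitude on $S^3$, the vacuum bubble is
\begin{equation}\label{bubble}
g=\Theta^{-2}\bigl(-d\tau^2+d\chi^2+\cos^2\!\chi\; g_{S^2}\bigr),\qquad \Theta=\cos\tau-k_\pm\sin\chi\quad(\pm\chi\ge0),
\end{equation}
on the region where $\Theta>0$. The two sides have constant curvature $\lambda_\pm$. The wall $\chi=0$ is a three-dimensional de Sitter space with $K=k_\pm\gamma$. The slice $\tau=0$ is closed precisely if
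\begin{equation}\label{closed}
k_+<1\quad\text{and}\quad k_->-1 .
\end{equation}
This holds for every tension if at least one of $\lambda_\pm$ is positive. It also holds for the Vilenkin--Ipser--Sikivie wall, which has $k_\pm=\mp1$.

To describe the late stage of the expansion, put $v_\pm=k_\pm$ if $\lambda_\pm>0$ and $v_\pm=0$ otherwise. For small $\delta>0$ let $\delta y^1,\delta y^2$ be normal coordinates on $S^2$, and define $t,x$ by
\begin{equation}\label{zoom}
\cos\tau-v\sin\chi=\delta e^{-t},\qquad \chi=\delta x .
\end{equation}
As $\delta\to0$, \eqref{bubble} converges smoothly on compact sets to the \emph{planar solution} with orthonormal frame
\begin{equation}\label{planar}
\eo_0=n\,\pd_t,\quad \eo_A=ne^{-t}\pd_A,\quad \eo_3=n(e^{-t}\pd_x+v\,\pd_t),\qquad n=1+(v-k)xe^t .
\end{equation}
Note that $n\ge1$ by \eqref{closed}, and that $n=1$ on the wall and on each side with $\lambda>0$. We have
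\begin{equation}\label{comm}
[\eo_0,\eo_A]=-\eo_A,\qquad[\eo_3,\eo_A]=-k\eo_A,\qquad[\eo_0,\eo_3]=k\eo_0-\eo_3,
\end{equation}
so the connection coefficients in this frame are constant on either side. Moreover,
\begin{equation}\label{logn}
\eo_0\log n=n-1,\qquad \eo_3\log n=nv-k .
\end{equation}

We can now state the main result. Time reversal gives the corresponding statement for the past.

\begin{theorem}\label{main}
Let $\kappa>0$, assume \eqref{closed}, and let $0<\vartheta<1$. All compatible data sufficiently close to those of \eqref{bubble} at $\tau=0$ have a smooth future development $(M,g)$, solving \eqref{eq}, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The wall is future causally geodesically complete. Outside a compact set it is $[0,\infty)\times S^2$ with metric
\[ \gamma=-dt^2+e^{2t}\bigl(\gamma_\infty+O(e^{-\vartheta t})\bigr) \]
for a Riemannian metric $\gamma_\infty$ on $S^2$.
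\item The function $t$ extends to a time function on a region which contains, up to a compact set, a neighborhood of the closure of the causal past of the wall. On this region there is an orthonormal frame in which the Weyl tensor is $O(e^{-\vartheta t})$ and the connection coefficients differ from those of \eqref{planar} by $O(e^{-\vartheta t})$. In particular, $\phi=O(e^{-\vartheta t})$.
\item Every future inextendible causal geodesic which eventually stays in the union of the sides with $\lambda>0$ is future complete. In particular, $(M,g)$ is future causally geodesically complete if $\lambda_+>0$ and $\lambda_->0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Non-symmetric compatible data arise, for example, as follows. Let $\lambda_+\ge0$. There are scalar-flat metrics $h$ on $\mathbb R^3$ which are not flat, are arbitrarily close to the Euclidean metric, and are Schwarzschild outside a given ball \cite{CD,Co}. With second fundamental form $\sqrt{\lambda_+}\,h$ they describe a packet of gravitational waves whose exterior field is spherically symmetric. Placing it at the pole of $S_+$ and attaching a spherical wall gives compatible data. The theorem then controls the collision of the waves with the wall.
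\end{remark}

\section{The reduced equations}\label{sec_red}

\subsection{The gauge}

Let $e_I$ be an orthonormal frame with coframe $\theta^I$ and connection forms $\omega_{IJ}=g(e_I,\nabla e_J)$. We use coordinates $(t,x,y^1,y^2)$ with $M_\pm=\{\pm x\ge0\}$ and call the level sets of $x$ \emph{leaves}. Given a smooth function $n(t,x)>0$ with $n(t,0)=1$, the gauge conditions are
\begin{equation}\label{gauge}
\begin{gathered}
e_0=n\,\pd_t,\qquad e_A=e_A^i\pd_i,\qquad e_3=\nu\,\pd_x+\beta^0\pd_t+\beta^i\pd_i,\\
\omega_{ab}(e_0)=0,\qquad \omega_{a3}=K_{ab}\theta^b+\alpha_a\theta^3,\qquad K_{ab}=k\eta_{ab}+\phi_{ab},
\end{gathered}
\end{equation}
with $\phi$ symmetric and trace-free. We write $\omega_I$ for the matrix $(\omega_{ab}(e_I))$ and $D_I=e_I+\omega_I$ for the corresponding derivative of tensors with indices $a,b,\dots$. The index of $D_I$ is always treated as a fixed label. We set $(\curl\psi)_{ab}=\epsilon_a{}^{cd}D_c\psi_{db}$.

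For a tensor $W$ with the symmetries of the Weyl tensor put $\mathcal W=W+\ii\,{}^*W$. It is determined by the complex symmetric trace-free tensor $\Psi_{ab}=\mathcal W_{a3b3}$, namely by $\mathcal W_{a3cd}=\ii\epsilon_{cd}{}^b\Psi_{ab}$ and $\mathcal W_{abcd}=-(\eta\wedge\Psi)_{abcd}$, where
\[ (\eta\wedge\Psi)_{abcd}=\eta_{ac}\Psi_{bd}+\eta_{bd}\Psi_{ac}-\eta_{ad}\Psi_{bc}-\eta_{bc}\Psi_{ad}. \]
It follows that
\begin{equation}\label{nabla}
\nabla_I\Psi_{ab}:=(\nabla_{e_I}\mathcal W)_{a3b3}=D_I\Psi_{ab}-\ii\,\omega_{c3}(e_I)\bigl(\epsilon_a{}^{cd}\Psi_{db}+\epsilon_b{}^{cd}\Psi_{ad}\bigr).
\end{equation}
Our unknowns are
\[ U=(u,\nu,\beta,\omega_3,\alpha),\qquad u=(e_A^i,\omega_A,\phi,\Xi),\qquad \Xi=\Psi-k\phi . \]
We always require $U$ to be \emph{admissible}, i.e., $\det(e_A^i)>0$, $\nu>0$ and $|\beta^0|<n$. The last condition says that the level sets of $t$ are spacelike.

For arbitrary $U$ put $R=W+\frac\lambda2\,\eta\wedge\eta$ and define the \emph{residuals}
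\begin{align*}
T^I&=d\theta^I+\omega^I{}_J\wedge\theta^J,\\
Z_{IJ}&=d\omega_{IJ}+\omega_{IK}\wedge\omega^K{}_J-\tfrac12R_{IJKL}\theta^K\wedge\theta^L,\\
Y_{ab}&=\epsilon_a{}^{cd}\nabla_c\Psi_{db}-\ii\nabla_3\Psi_{ab}.
\end{align*}
On a leaf, $Z_{ab}=0$ is the Gauss equation. It says that $D$ has curvature
\begin{equation}\label{gauss}
R^\gamma=\tfrac12\eta\wedge\eta+\tfrac12\phi\wedge\phi-\eta\wedge\re\Xi,
\end{equation}
an expression which does not involve $k$. The components of $Z'_a=Z_{a3}-K_{ac}T^c-\alpha_aT^3$ are the Codazzi and Riccati residuals
\begin{align*}
H_{ba}&:=\tfrac12\epsilon_b{}^{cd}Z_a'(e_c,e_d)=(\curl\phi-\im\Psi)_{ba},\\
P_{ba}&:=Z_a'(e_b,e_3)\\
&\phantom{:}=D_b\alpha_a-\alpha_a\alpha_b-\eta_{ab}-D_3\phi_{ab}-2k\phi_{ab}-\phi_{ac}\phi^c{}_b-\re\Psi_{ab}.
\end{align*}

\begin{definition}
A smooth $U$ is a \emph{solution} if $T$, $Z$, $Y$ and $[u]$ vanish. It is a \emph{formal solution} if they vanish to infinite order at $t=0$.
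\end{definition}

The metric defined by a solution clearly satisfies \eqref{eq}. Conversely, let a slice $S$ be given. Choose coordinates $(x,y)$ on $S$ and a frame along $S$ with $e_A$ tangent to the level sets of $x$. On $S\cap\Sigma=\{x=0\}$ we require that $e_3$ is normal to $\Sigma$ and that $y$ and $e_a$ agree from both sides.

\begin{lemma}\label{lem_gauge}
Near $S$, these choices put any smooth solution of \eqref{eq} into the gauge \eqref{gauge} with $S=\{t=0\}$, and the resulting $U$ is a solution. Compatible data yield a formal solution. In both cases $U|_{t=0}$ is determined by the data and the choices, and depends continuously on them.
\end{lemma}
\begin{proof}
Extend the metric of each side smoothly across $\Sigma$. Through each level set of $x$ in $S$ there is a unique timelike hypersurface with $\tr K=3k$ and initial normal $e_3$, this being a quasilinear wave equation for a graph. These are the leaves, and $\Sigma$ is one of them. Extend $e_a$ by parallel transport in the leaves along their geodesics with initial velocity $e_0$. Keep $y$ constant along these geodesics and solve $e_0t=n$. The Gauss lemma gives $e_At=0$, so \eqref{gauge} holds.

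On $\Sigma$ the construction is intrinsic, hence $e_A^i$, $\omega_A$ and $\phi$ do not jump. By \eqref{gauss} and $H=0$, neither does $\Xi$. For compatible data all of this holds to infinite order at $S$.

The data determine the frame, the pullback of $\omega_{IJ}$ to $S$ and, by the Gauss--Codazzi equations of $S$, the Weyl tensor. The remaining quantities $\omega_{a3}(e_0)=K_{a0}$ follow from the symmetry and the trace of $K$.
\end{proof}

\subsection{The evolution equations}

For a $3\times3$ matrix $X$ let $\widehat X$ be the symmetric trace-free part of $(X_{AB})$. A symmetric trace-free $\psi$ is given by $p=\psi_{00}$, $q_A=\psi_{0A}$ and $\widehat\psi$. We use the real inner product $\langle\cdot,\cdot\rangle$ with $|\psi|^2=\frac12|p|^2+|q|^2+|\widehat\psi|^2$. Define
\[
\J(p,q,\widehat\psi)=(0,0,\epsilon_{0AC}\widehat\psi_{CB}),\qquad
\xi_A\sigma^A(p,q,\widehat\psi)=\bigl(\xi_Aq_A,\ \xi_A\widehat\psi_{AB}+\tfrac12\xi_Bp,\ \widehat{\xi\otimes q}\bigr).
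\]
Then $\J$ is skew with norm $1$, and the $\sigma^A$ are symmetric with $|\xi_A\sigma^A|\le|\xi|$. We put $\cT=e_0-\sigma^Ae_A$. More generally, a \emph{leaf system} is a system $e_0w-\mathsf M^Ae_Aw=F$ with constant symmetric matrices satisfying $|\xi_A\mathsf M^A|\le|\xi|$. It is symmetric hyperbolic on each leaf.

For trace-free $X$ let $\Pi X$ be the symmetric trace-free tensor with $(\Pi X)_{0c}=\epsilon_c{}^{ab}X_{ab}$ and $\widehat{\Pi X}=-\J\widehat X$. Direct computation gives, for symmetric trace-free $\psi$,
\[ \Pi\curl\psi=(D_0-\sigma^AD_A)\psi,\qquad(\Pi\curl\psi)_{0b}=-D^a\psi_{ab},\qquad\Pi\psi=-\J\psi . \]
The kernel of $\Pi$ consists of the symmetric $X$ with $\widehat X=0$. For such $X$,
\begin{equation}\label{ac}
e^aX_{a0}=-e_0p+e_Aq_A,\qquad e^aX_{aB}=-e_0q_B+\tfrac12e_Bp,
\end{equation}
so prescribing $e^aX_{ab}$ gives a leaf system.

The \emph{reduced equations} are
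\[ T^I(e_0,\cdot)=0,\quad Z_{ab}(e_0,\cdot)=0,\quad P_{0A}=P_{A0},\quad P^a{}_a=0,\quad\Pi H=0,\quad\Pi Y=0 . \]
Written out, with \eqref{nabla} used for the last one, they read
\begin{gather}
[e_0,e_A]=-\omega_{B0}(e_A)e_B,\qquad[e_0,e_3]=K^a{}_0e_a-\omega_{B0}(e_3)e_B+\alpha_0e_3,\label{R1}\\
e_0(\omega_{ab}(e_I))=\omega_{ab}([e_0,e_I])+(\omega_{a3}\wedge\omega_{b3})(e_0,e_I)+R_{ab0I},\label{R2}\\
D_0\alpha_A=D_A\alpha_0,\qquad D_0\alpha_0=D_A\alpha_A-\alpha^a\alpha_a-\phi^{ab}\phi_{ab}-3,\label{R3}\\
(D_0-\sigma^AD_A)\phi+\J\im\Psi=0,\label{R4}\\
(D_0-\sigma^AD_A+\ii\J D_3+3\ii k\J)\Psi-2\alpha_0\widehat\Psi=\phi*\Psi+\alpha_A*\Psi .\label{R5}
\end{gather}
Subtracting $k$ times \eqref{R4} from \eqref{R5} gives
\begin{equation}\label{R6}
(D_0-\sigma^AD_A)\Xi+\ii\J(D_3\Xi+kD_3\phi)=\text{a polynomial in }k,\phi,\alpha,\Xi,
\end{equation}
whose $0b$-components are
\begin{equation}\label{div}
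D^a\Xi_{ab}=\ii\epsilon_b{}^{cd}\phi_c{}^a\Xi_{ad}.
\end{equation}
Equations \eqref{R1}--\eqref{R4} form a leaf system for all unknowns except $\Xi$. We call \eqref{div} and the equations for $e_A^i,\omega_A,\phi$ the \emph{intrinsic equations}. They involve only $u$ and $n$, and not $k$.

A \emph{domain of dependence} is a set $\bigcup_t\{t\}\times Q_t$, where the $Q_t$ are closed coordinate boxes whose interiors meet $\{x=0\}$ and whose faces move inwards with speed at least
\begin{equation}\label{speed}
\Bigl(\nu+\sum|e_A^i|+\sum|\beta^i|\Bigr)\big/\bigl(n-|\beta^0|\bigr).
\end{equation}
This quantity bounds the coordinate speed of causal curves and all characteristic speeds below. The faces therefore contribute with a favorable sign to every energy estimate.

\begin{proposition}\label{constr}
If $U$ satisfies the reduced equations on a domain of dependence and $T,Z,Y$ vanish at $t=0$, then they vanish identically.
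\end{proposition}
\begin{proof}
We work on one side. Let $d^\nabla$ be the exterior covariant derivative and put $\cY_{IJ}=\frac12\nabla\mathcal W_{IJKL}\wedge\theta^K\wedge\theta^L$. This form is self-dual in $IJ$, so it is determined by $\cY_{a3}$ and also by $\re\cY$. We have $\frac12\epsilon_b{}^{cd}\cY_{a3}(e_3,e_c,e_d)=Y_{ba}$. The component $\cY_{a3}(e_0,e_1,e_2)$ is a multiple of $(\Pi Y)_{0a}$, so $\cY$ vanishes on the leaves. The Bianchi identities give
\[ d^\nabla T^I=Z^I{}_J\wedge\theta^J,\qquad d^\nabla Z_{IJ}=-\re\cY_{IJ}-R_{IJKL}T^K\wedge\theta^L . \]
Write $\equiv$ for equality modulo linear combinations of residuals with smooth coefficients. Then $dT\equiv0$, $dZ\equiv0$ and $dZ'\equiv0$. Applying $d^\nabla$ once more gives $d\cY\equiv0$.

First pull the identities back to a leaf, where they involve only the pullbacks of $T$ and $Z$. They give $e_0(T^I(e_1,e_2))\equiv0$, $e_0(Z_{ab}(e_1,e_2))\equiv0$ and $e^aH_{ab}\equiv0$. As $\Pi H=0$, this is a homogeneous leaf system by \eqref{ac}. Hence $T$ and $Z$ vanish on the leaves.

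It follows that the form $\alpha=\alpha_a\theta^a$ on a leaf satisfies $d\alpha(e_a,e_b)=P_{ab}-P_{ba}$. The reduced equations give $d\alpha(e_0,\cdot)=0$. Thus $d\alpha$ is invariant under the flow of $e_0$ and vanishes, so $P$ is symmetric and trace-free.

The remaining components of the identities now read
\[ e_0(T^I(e_A,e_3))\equiv0,\quad e_0(Z_{ab}(e_A,e_3))\equiv0,\quad\curl P\equiv0,\quad e^aY_{ab}\equiv0 . \]
Apply $\Pi$ to the third equation and \eqref{ac} to the fourth. The result is a homogeneous leaf system for all remaining residuals.
\end{proof}

\section{Local theory}\label{sec_loc}

We write $\pd=(\pd_t,\pd_1,\pd_2)$ for the \emph{tangential} derivatives and set
\[ |w|_s^2(t,x)=\sum_{|\ell|\le s}\int|\pd^\ell w|^2\,dy . \]
Solutions will be obtained as limits of a net in which the jump of $k$ is smoothed out. We therefore treat two cases together.
\begin{enumerate}[label=(\alph*)]
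\item \emph{Thin case.} Here $k=k_\pm$ and $\mu=\kappa\delta_0$, and $U$ is a solution on a domain of dependence.
\item \emph{Regularized case.} Here $(x,y)$ ranges over a torus and all fields are smooth across $x=0$. The function $k(x)$ satisfies $k'=-m+O(1)$ with $m\ge0$, and $\mu=m\,dx$. The unknown $U$ solves \eqref{R1}--\eqref{R4} and \eqref{R6}, with given functions $G$ added to their frame components.
\end{enumerate}

\subsection{The energy identity}

Let $\psi$ (complex) and $f$ (real) be symmetric trace-free fields with
\begin{equation}\label{model}
\cT\psi+\ii\J(e_3\psi+\nu mf)=F,\qquad\cT f+\J\im\psi=F' .
\end{equation}
In the thin case we omit the term containing $m$ and require $[\psi]=-\kappa f$ instead; the second equation is then needed only on the wall. Write $\nu^{-1}(\cT+\ii\J e_3)=A^0\pd_t+A^i\pd_i+\ii\J\pd_x$. These matrices are symmetric, and $A^0=\nu^{-1}(n+\ii\beta^0\J)$ is positive.

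\begin{lemma}\label{energy}
The energy $\cE=\int\langle A^0\psi,\psi\rangle\,dx\,dy+\int n|f|^2\,d\mu\,dy$ satisfies
\begin{multline*}
\cE'\le\int\langle2\nu^{-1}F+(\pd_tA^0+\pd_iA^i)\psi,\psi\rangle\,dx\,dy\\
+\int\langle2F'+(\pd_tn-\sigma^A\pd_ie_A^i)f,f\rangle\,d\mu\,dy .
\end{multline*}
\end{lemma}
\begin{proof}
Multiply the equations by $2\nu^{-1}\psi$ and $2f$, respectively, and integrate by parts. Besides the stated terms, the second equation contributes $-2\int\langle f,\J\im\psi\rangle\,d\mu\,dy$. In the regularized case the first equation contributes the integral of $-2m\langle\ii\J f,\psi\rangle=2m\langle f,\J\im\psi\rangle$. In the thin case it contributes the integral over both sides of
\[ -2\langle\ii\J\pd_x\psi,\psi\rangle=2\pd_x\langle\re\psi,\J\im\psi\rangle . \]
At the wall this leaves $-2\langle[\re\psi],\J\im\psi\rangle=2\kappa\langle f,\J\im\psi\rangle$. In both cases the two contributions cancel.
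\end{proof}

After the first equation of \eqref{model} is divided by $\nu$, the $x$-derivative, the coupling terms and the jump condition all commute with $\pd^\ell$. Hence $(\pd^\ell\psi,\pd^\ell f)$ again satisfies \eqref{model}, and the commutators contain only tangential derivatives of order at most $|\ell|$.

\subsection{A priori estimates}

Put $V=(U,\pd U,\pd_xu)$. Let $D\phi$ stand for the derivatives $D_c\phi$, and $\zeta$ for the components of $T^a$ and $Z_{ab}$ along the leaves. Define
\[ \cN_s^2=\int|V|_s^2\,dx+\sup_x|V|_{s-1}^2+\int\bigl(|D\phi|_s^2+|\zeta|_s^2\bigr)\,d\mu . \]
We work on a bounded time interval, on which $U$ is assumed to stay in a compact set of admissible values. Constants may depend on this set, on upper and lower bounds for the size of the boxes, and on bounds for the following quantities:
\begin{itemize}
\item $k$, $k'+m$ and the mass of $\mu$;
\item $n$, $\pd_xn$, $G$ and their tangential derivatives;
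\item $\pd_xG$ and its tangential derivatives, for the intrinsic equations only.
\end{itemize}

\begin{proposition}\label{apriori}
\begin{enumerate}[label=(\roman*)]
\item For $s\ge8$, with $C$ depending also on $s$ and $\sup_{[0,t]}\cN_{s-1}$,
\[ \cN_s(t)^2\le C\Bigl(1+\cN_s(0)^2+\int_0^t\cN_s^2\Bigr). \]
\item Suppose all $\cN_s$ are bounded. On any set of leaves where all derivatives of $k$, $n$, $G$ and $U|_{t=0}$ are bounded, all derivatives of $U$ are bounded in terms of these bounds.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) By the Sobolev inequality in $y$, $\cN_{s-1}$ bounds the tangential derivatives of $V$ of order at most $s/2$ pointwise. Hence for $r\le s$ every smooth function $\Phi$ of $V$ and the given quantities satisfies $|\Phi(V)|_r\le C(1+|V|_r)$. The commutators of $\pd^\ell$ with the frame which occur below obey the same bound. Let $r\in\{s-1,s\}$ and put, on each leaf,
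\[ B_r=1+|V(0)|_r^2+\int_0^t|V|_r^2 . \]

\emph{Step 1: estimates on a leaf.} The unknowns $w$ other than $\Xi$ satisfy a leaf system whose right-hand side is a function of $U$. Thus $|w|_{r+1}^2\le CB_r$. Differentiating the intrinsic equations in $x$ gives a leaf system for $\pd_x(e_A^i,\omega_A,\phi)$ whose right-hand side is a function of $V$ and does not contain $k'$. Thus $|\pd_x(e_A^i,\omega_A,\phi)|_r^2\le CB_r$.

To estimate $\pd_x\Xi$, consider the trace-free tensor
\[ X_{ab}=\epsilon_a{}^{cd}e_c\Xi_{db}-\ii(e_3\Xi_{ab}+ke_3\phi_{ab}). \]
By \eqref{R6}, $\Pi X$ is a function of $U$. By the intrinsic equations, $e^a\Xi_{ab}$ and $e^a\phi_{ab}$ are functions of $u$. Commuting frame vectors therefore shows that $e^aX_{ab}$ is a function of $V$. Subtract from $X$ a fixed linear function of $\Pi X$ so as to obtain an element of $\ker\Pi$. By \eqref{ac} it satisfies a leaf system whose right-hand side is a function of $V$. Solving the definition of $X$ for $\pd_x\Xi$, we arrive at
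\begin{equation}\label{leafest}
|V|_r^2\le C\bigl(B_r+|\Xi|_{r+1}^2\bigr).
\end{equation}

\emph{Step 2: the curvature of the leaves.} The components $\zeta(e_0,e_A)$ are given by $G$. On a leaf, $T^a$ is the torsion of $D$ and $Z_{ab}$ is the difference between its curvature and \eqref{gauss}. In the Bianchi identities of $D$, derivatives of $\Xi$ enter only through $D^a\re\Xi_{ab}$, which is given by \eqref{div}. Hence $e_0(\zeta(e_1,e_2))$ is a function of $u$, $D\phi$ and $\zeta$. Since $|u|_s\le C\cN_s$ on every leaf, $\int|\zeta|_s^2\,d\mu$ obeys the bound claimed in (i).

\emph{Step 3: the coupled estimate.} Apply $D_c$ to \eqref{R4} and \eqref{R6}. The pair
\[ \psi=D_c\Xi+kD_c\phi,\qquad f=D_c\phi \]
then satisfies \eqref{model}, and $F$ is a function of $V$. The coefficients of $[D_c,D_d]$ are polynomials in $u$ and $\zeta$. Therefore $F'$ is a function of $u$, $D\phi$ and $\zeta$ alone, and $\int|F'|_s^2\,d\mu\le C(1+\cN_s^2)$. This is the reason for using $D_c$: a coordinate derivative would produce $\pd\omega_A$, which we do not control to this order on the wall.

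Now apply Lemma \ref{energy} to $\pd^\ell(\psi,f)$ for $|\ell|\le s$. The commutators in the second equation are bounded by $C(1+|u|_s+|f|_s)$. We obtain the claimed bound for $\int|\psi|_s^2\,dx$ and $\int|D\phi|_s^2\,d\mu$. Together with Step 1 and $\int|U|_s^2\,dx\le C\cN_{s-1}^2$, this bounds $\int|\Xi|_{s+1}^2\,dx$. By \eqref{leafest} it bounds $\int|V|_s^2\,dx$. Finally, $\sup_x|\Xi|_s^2\le C\int|V|_s^2\,dx$, and \eqref{leafest} with $r=s-1$ completes the proof of (i).

(ii) Equation \eqref{R6} expresses $\pd_x\widehat\Psi$ through $U$ and $\pd U$. By \eqref{div} and \eqref{ac}, the components $\Psi_{0b}$ and the unknowns $w$ satisfy a leaf system in which $\widehat\Psi$ and $\pd\widehat\Psi$ appear as sources. Suppose that all tangential derivatives of $\pd_x^jU$ are bounded for $j\le l$. Then so are those of $\pd_x^{l+1}\widehat\Psi$. The field $\pd_x^{l+1}(w,\Psi_{0b})$ satisfies a linear leaf system whose coefficients and sources have bounded tangential derivatives. The claim follows by induction.
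\end{proof}

The norms include time derivatives, so $\cN_7(t)\le\cN_7(0)+C\int_0^t\cN_8$. By Gronwall's lemma, $\cN_8$ therefore stays bounded, and $U$ stays in a compact admissible set, for a time depending only on $\cN_8(0)$ and the bounds listed above. By induction on $s$, all $\cN_s$ stay bounded as long as $\cN_7$ does.

\subsection{Existence and continuous dependence}

\begin{proposition}\label{exist}
Every formal solution on a closed box $Q$ is the Taylor series of a solution. For a short time, this solution is defined on any domain of dependence with base $Q$.
\end{proposition}
\begin{proof}
Regard $Q$ as a subset of a torus, and extend $k$ and $n$ so that they are smooth away from $x=0$. By extending the Taylor coefficients and using Borel's lemma we find an admissible $U^*$ on the torus with $[u^*]=0$ and with the given Taylor series on $Q$. Let $\mathcal R(U^*)$ be its error in \eqref{R1}--\eqref{R4} and \eqref{R6}. Let $G$ be a Borel sum of the Taylor series of $\mathcal R(U^*)$ in $t$, formed with the same cutoffs on both sides. Then $G$ vanishes over $Q$, its intrinsic components do not jump, and $G^\flat=\mathcal R(U^*)-G$ vanishes to infinite order at $t=0$.

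Let the subscript $\e$ denote convolution in $x$ with a nonnegative mollifier $\varrho_\e$ supported in $[-\e,\e]$. Let $\mathcal R_\e$ be the operator with coefficients $k_\e$ and $n_\e$. We solve
\[ \mathcal R_\e(U^\e)=\mathcal R_\e(U_\e^*)-G^\flat_\e,\qquad U^\e|_{t=0}=U^*_\e|_{t=0}. \]
This is the regularized case with $m=\kappa\varrho_\e$. In $\mathcal R_\e(U^*_\e)$, $x$-derivatives fall only on $u^*_\e$ and $n_\e$, which are uniformly Lipschitz together with their tangential derivatives. The intrinsic components involve no other fields. Hence the bounds required in Proposition \ref{apriori} are uniform in $\e$. So are the numbers $\cN_s(0)$, because $U^\e$ and $U^*_\e$ have the same Taylor series.

With $\Xi+k_\e\phi$ in place of $\Xi$, the system is quasilinear symmetric hyperbolic. It thus has a smooth solution as long as the latter stays bounded in $C^1$ with values in a compact admissible set \cite[Chapter 2]{Ma}. By Proposition \ref{apriori}, all $U^\e$ exist on a common time interval. There the $u^\e$ are uniformly Lipschitz, and all derivatives of $U^\e$ are uniformly bounded on $\{|x|\ge\e\}$. A subsequence converges to a field $U$ which is smooth on either side, has $[u]=0$, and solves the reduced equations over $Q$. It has the given Taylor series, so Proposition \ref{constr} applies.
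\end{proof}

For a solution, the following facts allow us to differentiate the equations once and obtain a closed system:
\begin{equation}\label{closure}
\begin{minipage}{0.85\textwidth}
\emph{The commutators $[D_I,D_J]$ are combinations of the $D_K$ and of terms of order zero, with coefficients polynomial in $\omega_I,\alpha,\phi,\Psi$. The equation $Y=0$ expresses $D_3\Psi$ through $D_c\Psi$, and $P=0$ expresses $D_c\alpha$ through $D_3\phi$, up to such polynomials.}
\end{minipage}
\end{equation}

\begin{proposition}\label{unique}
Two solutions which agree at $t=0$ agree on any set where both are defined and which is a domain of dependence for one of them.
\end{proposition}
\begin{proof}
Put $U'=(U,D_c\Psi,D_I\phi)$. By \eqref{closure}, $(U,D_I\phi)$ satisfies a leaf system whose right-hand side is a function of $U'$, where for $\Psi$ we use $e_0\Psi=D_0\Psi$. The pair $(D_c\Psi,D_c\phi)$ satisfies \eqref{model} with $F$ a function of $U'$ and $F'$ a function of $(u,D\phi)$. Also $\pd_x\Psi$ is a function of $U'$.

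Subtract the equations for the two solutions, and let $\Delta$ denote differences. The trace inequality bounds $\Delta\Psi$ in $L^2$ of the wall by $\Delta U'$ in $L^2(Q_t)$. Lemma \ref{energy} and the energy estimate for leaf systems therefore show that
\[ E=\int|\Delta U'|^2\,dx\,dy+\kappa\int_{x=0}|\Delta(e_A^i,\omega_A,\phi,D\phi)|^2\,dy \]
satisfies $E(t)\le C\int_0^tE$. Hence $E=0$.
\end{proof}

\begin{corollary}\label{cont}
\begin{enumerate}[label=(\roman*)]
\item Let $U$ be a solution on a domain of dependence over a bounded interval $[0,t_1)$, whose boxes do not degenerate. If $U$ stays in a compact admissible set and $\sup_x|U|_8$ is bounded, then $U$ extends beyond $t_1$.
\item The time of existence is bounded below in terms of finitely many derivatives of $U|_{t=0}$ and a compact admissible set containing its values. On this time interval, $U$ depends continuously on $U|_{t=0}$ in $C^\infty$.
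\end{enumerate}
\end{corollary}
\begin{proof}
For a solution, $T=Z=Y=0$ expresses $\pd_xu$ through $U$ and $\pd U$. Thus in (i) $\cN_7$ is bounded. By Proposition \ref{apriori}, $U$ extends smoothly to $t=t_1$, where Proposition \ref{exist} applies. Claim (ii) follows from (i), the a priori bounds, the Arzel\`a--Ascoli theorem and Proposition \ref{unique}.
\end{proof}

\begin{proposition}\label{cauchy}
Let $g$ solve \eqref{eq} on a neighborhood of $[0,1]\times S$, where $S$ is closed, the wall is a product, and each $\{t\}\times S$ is a slice. Suppose a sequence of compatible data converges to the data of $g$ at $t=0$. Then almost all of them are induced by solutions $g_j$ of \eqref{eq} on $[0,1]\times S$, and $g_j\to g$ in $C^\infty$.
\end{proposition}
\begin{proof}
It suffices to treat a time step whose length depends only on $g$. Cover the initial slice by finitely many boxes, such that smaller concentric boxes still cover it. Boxes away from the wall are treated with $\kappa=0$. Over the $l$-th box put $g$ into the gauge \eqref{gauge} with $n=1$. Lemma \ref{lem_gauge} and Corollary \ref{cont} give solutions $g_j^l\to g$ on a neighborhood of the smaller box. This neighborhood depends only on $g$, and by compactness its size is uniform in the choice of the initial slice.

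Over an overlap, put $g_j^l$ into the gauge of the $l'$-th box. This requires solving wave equations and ordinary differential equations whose coefficients and data converge. For large $j$ it is therefore possible on a slightly smaller set, and Proposition \ref{unique} yields isometries between $g_j^l$ and $g_j^{l'}$. They converge to the identity, preserve the wall and fix the slice pointwise. The last property determines them uniquely, so they agree on triple overlaps.

Now glue the boxes one at a time. Cut off the isometry with the part already constructed, using charts in which the slice and the wall are coordinate hyperplanes. This gives diffeomorphisms converging to the identity, by which we pull back the next $g_j^l$. After shrinking the sets slightly, the metrics agree on the overlap.
\end{proof}

\section{The decay estimate}\label{sec_decay}

We now perturb the planar solution $\mathring U$, taking for $n$ the function in \eqref{planar}. We assume \eqref{closed} and allow $\kappa\ge0$. By \eqref{comm}, $\mathring U$ has
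\[ \omega_{B0}=\theta^B,\qquad\omega_{12}=0,\qquad(\alpha_0,\alpha_1,\alpha_2)=(-1,0,0),\qquad\phi=\Psi=0 . \]
Let $\widetilde\omega_I$ and $\widetilde\alpha$ be the deviations of $\omega_I$ and $\alpha$ from these constant values, and put
\[ z=(\Psi,\phi,\widetilde\omega_A,\widetilde\alpha,\widetilde\omega_3). \]
The deviation $h$ of the frame is defined by
\[ e_A=\eo_A+h_A^B\eo_B,\qquad e_3=\eo_3+h^0\eo_0+h^B\eo_B+h^3(\eo_3-k\eo_0). \]

Fix $\rho\ge1$. Put $\rho_\pm=\rho$ if $\lambda_\pm>0$ and $\rho_\pm=0$ otherwise, and let $c_0=12/(1-\max|v_\pm|)$. Define
\begin{equation}\label{domain}
Q_t=\{\,|y^i|\le\rho+c_0e^{-t},\ \ \pm x\le\rho_\pm+c_0e^{-t}\,\},\qquad\Omega=\bigcup_{t\ge0}\{t\}\times Q_t .
\end{equation}
On $\Omega$ the function $n$ and its tangential derivatives are bounded. If $h$ is small, then \eqref{speed} is at most $\frac12c_0e^{-t}$, so $\Omega$ is a domain of dependence.

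\begin{theorem}\label{decay}
Let $0<\vartheta<1$. There are $\e_0,C>0$ such that every formal solution on $Q_0$ with $\e:=\|(U-\mathring U)|_{t=0}\|_{C^{10}}\le\e_0$ extends to a solution on all of $\Omega$, and
\[ \sup_x|z|_8\le C\e e^{-\vartheta t},\qquad\sup_x|h|_8\le C\e . \]
Moreover, $h_A^B$ converges on the wall at the rate $e^{-\vartheta t}$.
\end{theorem}

\begin{proof}
\emph{Step 1: the equations for the curvature.} For the planar connection one computes
\[ -\sigma^A\omega_A\,(p,q,\widehat\psi)=(3p,3q,\widehat\psi)=:\sC\psi , \]
so that $\sC\ge1$. In \eqref{R5} the term $-2\alpha_0\widehat\Psi$ raises the last entry to $3$. Put
\[ \tD_I=e_I+\widetilde\omega_I,\qquad\tD'=\tD_3-k\tD_0,\qquad L_j=\cT+\ii\J e_3+j(1+\ii k\J). \]
We write $\approx$ for equality modulo \emph{errors}. An error is a component of $(\Psi,\phi,\tD_c\Psi,\tD_I\phi)$ multiplied by a polynomial in $z$ without constant term. Equations \eqref{R5} and \eqref{R4} become
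\begin{equation}\label{E1}
L_3\Psi\approx0,\qquad(\cT+\sC)\phi+\J\im\Psi\approx0 .
\end{equation}

The operators $\tD_I$ and $D_I$ differ by constant matrices. By \eqref{closure}, the coefficients of $[\tD_I,\tD_J]$ are therefore polynomials in $z$, and at $z=0$ they are given by \eqref{comm}. We differentiate \eqref{E1}, using \eqref{closure} to remove $\tD_3\Psi$ and $\tD_c\widetilde\alpha$ from the nonlinear terms. This gives
\begin{align}
L_4\tD_A\Psi&\approx0,&(\cT+\sC+1)\tD_A\phi+\J\im\tD_A\Psi&\approx0,\label{E2}\\
L_4\tD_0\Psi&\approx-3(1+\ii k\J)\Psi,&(\cT+\sC)\tD_0\phi+\J\im\tD_0\Psi&\approx-\sigma^A\tD_A\phi,\label{E3}\\
&&(\cT+\sC+1)\tD'\phi+\J\im\tD'\Psi&\approx0 .\label{E4}
\end{align}
In the equations for $\phi$ and $\tD_c\phi$, the errors contain no derivatives other than $\tD_c\phi$. On the wall we have $[\Psi]=-\kappa\phi$ and $[\tD_c\Psi]=-\kappa\tD_c\phi$.

\emph{Step 2: the equations for the gauge.} Expand \eqref{R2} and \eqref{R3} around $\mathring U$. Up to terms at least quadratic in $z$, each expression on the left below is a linear function of the quantities on the right:
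\begin{equation}\label{G}
\begin{array}{ll@{\qquad}l}
(e_0+2)\widetilde\omega_{B0}(e_A),&(e_0+1)\widetilde\omega_{12}(e_A):&\Psi,\phi;\\[2pt]
(e_0+4)\widetilde\alpha_0-e_A\widetilde\alpha_A,&(e_0+1)\widetilde\alpha_A-e_A\widetilde\alpha_0:&\widetilde\omega_A;\\[2pt]
(e_0+2)\widetilde\omega_{B0}(e_3),&(e_0+1)\widetilde\omega_{12}(e_3):&\Psi,\phi,\widetilde\alpha .
\end{array}
\end{equation}
By \eqref{R1} and \eqref{comm},
\begin{equation}\label{Gh}
e_0h_A^B,\quad e_0h^B,\quad e_0h^3,\quad(e_0+1)h^0
\end{equation}
are linear in $z$, with coefficients which are affine in $h$.

\emph{Step 3: the norms.} Let $\|w\|^2=\int|w|_8^2\,e^t\,dx$. Summing over $c$ and $I$, define
\begin{align*}
\cX_1&=\|\Psi\|+\|\tD_c\Psi\|+\sqrt\kappa\,\bigl(|\phi|_8+|\tD_c\phi|_8\bigr)\big|_{x=0},\\
\cX_2&=\sup_x|z|_8,\qquad\qquad\cX_3=\|\phi\|+\|\tD_I\phi\|+\sup_x|h|_8 .
\end{align*}
Suppose the solution exists up to time $t_1$, and let
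\[ \cM=\sup_{[0,t_1]}\bigl(e^{\vartheta t}(\cX_1+\cX_2)+\cX_3\bigr). \]
By the equations, all three quantities are at most $C\e$ at $t=0$. Assuming that $\cM$ is small, we shall prove
\begin{equation}\label{boot}
\cM\le C\mathcal A,\qquad\mathcal A:=\e+\cM^2,
\end{equation}
with $C$ independent of $t_1$.

Since $|\cdot|_8$ is an algebra norm, every error is bounded in $\|\cdot\|$ by $C\cX_2(\cX_1+\cX_3)$. On the wall, the errors in the equations for $\phi$ and $\tD_c\phi$ are bounded in $\sqrt\kappa\,|\cdot|_8$ by $C\cX_2(\cX_1+\cX_2)$. Both bounds are at most $C\cM^2e^{-\vartheta t}$.

We shall use the following fact, which is proved by induction. If $0\le\vartheta'<r$ and finitely many functions $E_l\ge0$ satisfy $E_l(0)\le C\mathcal A^2$ and
\begin{equation}\label{tri}
E_l'\le-2rE_l+C\sqrt{E_l}\,\Bigl(\sum_{l'<l}\sqrt{E_{l'}}+\mathcal Ae^{-\vartheta't}\Bigr),
\end{equation}
then $\sqrt{E_l}\le C\mathcal Ae^{-\vartheta't}$ for all $l$.

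\emph{Step 4: estimate of $\cX_1$.} Consider one of the pairs in \eqref{E1}--\eqref{E3}, with operator $L_j$. Let $\psi$ be $n^{-j}$ times its first member and $f$ its second member. As $n=1$ on the wall, the jump condition and the equation on the wall are unchanged. By \eqref{logn}, the operator acting on $\psi$ becomes, after division by $\nu=ne^{-t}(1+h^3)$,
\[ e^t(1+\ii v\J)(\pd_t+j)-\sigma^A\pd_A+\ii\J\pd_x+O(h)\cdot(e^t\pd_t,\ \pd_i,\ e^t). \]
Here $O(h)$ denotes coefficients whose norm $|\cdot|_8$ is at most $C|h|_8$. Thus $k$ has been replaced by $v$, and $1+\ii v\J$ is positive because $|v|<1$. On the wall, $\cT=\pd_t-e^{-t}(\sigma^i+O(h))\pd_i$.

Apply $\pd^\ell$ with $|\ell|\le8$, and let $\ell_0$ be the number of time derivatives. Differentiating $e^t$ replaces $j$ by $j+\ell_0$. All other terms arising from the factors $e^{\pm t}$ contain derivatives $\pd^{\ell'}(\psi,f)$ with $|\ell'|\le8$ and $\ell'_0<\ell_0$. The terms containing $h$ are bounded by $C\cX_3\cX_1\le C\cM^2e^{-\vartheta t}$.

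Now use Lemma \ref{energy}. Up to terms containing $h$ we have $\pd_tA^0=A^0$. The bulk part of the energy is therefore damped with coefficient $2(j+\ell_0)-1\ge5$. The wall part is damped with coefficient at least $2$, since $\sC\ge1$. Order the pairs as in \eqref{E1}--\eqref{E3}, and the derivatives of each pair by $\ell_0$. Then the energies satisfy \eqref{tri} with $r=1$ and $\vartheta'=\vartheta$, and so
\[ \cX_1\le C\mathcal Ae^{-\vartheta t}. \]

\emph{Step 5: estimate of $\cX_2$.} By $Y=0$ we have $\|e^{-t}\pd_x\Psi\|+\|\tD'\Psi\|\le C\cX_1$. In the variable $e^tx$, each side of $Q_t$ has length at least $c_0$. The Sobolev inequality in this variable gives $\sup_x|\Psi|_8\le C\cX_1$.

By \eqref{E1} and \eqref{G}, each of the remaining blocks $w=\phi,\widetilde\omega_A,\widetilde\alpha,\widetilde\omega_3$ satisfies a leaf system $(e_0-\mathsf M^Ae_A+\sC')w=F$ with constant $\sC'\ge1$. Up to quadratic terms, $F$ is linear in $\Psi$ and the preceding blocks. By \eqref{logn},
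\begin{equation}\label{leafdamp}
\Bigl(\pd_t+1+\frac{\sC'-1}n-e^{-t}(\mathsf M^i+O(h))\pd_i\Bigr)\frac wn=\frac F{n^2}.
\end{equation}
Apply $\pd^\ell$ and order the derivatives by $\ell_0$ as before. On each leaf we obtain \eqref{tri} with $r=1$ and $\vartheta'=\vartheta$, uniformly in $x$. Hence $\cX_2\le C\mathcal Ae^{-\vartheta t}$.

\emph{Step 6: estimate of $\cX_3$.} The equations for $\phi,\tD_A\phi,\tD_0\phi,\tD'\phi$ in \eqref{E1}--\eqref{E4} also take the form \eqref{leafdamp}. We regard the terms containing $\Psi$ as sources, which are bounded in $\|\cdot\|$ by $C\cX_1$. Integrating the energy inequalities of the leaves against $e^t\,dx$ gives \eqref{tri} with $r=\frac12$ and $\vartheta'=0$. Integrating \eqref{Gh} in time and using Step 5 gives $\sup_x|h|_8\le C\mathcal A$. This proves \eqref{boot}.

For small $\e$, \eqref{boot} and continuity imply that $\cM\le C\e$ as long as the solution exists. By Corollary \ref{cont}(i) it exists on all of $\Omega$. The convergence of $h_A^B$ follows from \eqref{Gh}.
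\end{proof}

\begin{corollary}\label{geod}
For small $\e_0$, a future directed causal geodesic in $\Omega$ which stays in the sides with $\lambda>0$ can be extended to infinite affine length unless it reaches a face.
\end{corollary}
\begin{proof}
Let $p^I$ be the frame components of its velocity. Then $\eta_{IJ}p^Ip^J$ is constant, and almost everywhere
\begin{align*}
\dot p^0&=-(p^1)^2-(p^2)^2-(p^3)^2-kp^0p^3+O(\e)(p^0)^2\\
&\le C-(1-|k|-C\e)(p^0)^2 .
\end{align*}
At almost all times spent in the wall $p^3=0$, so only values with $|k|<1$ matter. Hence $p^0$ is bounded, and so is $\dot t$. A geodesic of finite affine length thus has an endpoint in $\Omega$ and a limiting velocity.
\end{proof}

\section{Stability of the bubble}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Passing to a late time.} Fix $\rho$ large in terms of $k_\pm$, and let $S_\delta$ be the slice $\{\cos\tau-v\sin\chi=\delta\}$, $0<\tau<\pi$, of \eqref{bubble}. For small $\delta$ it is a spacelike graph $\tau=\tau_\delta(\chi)$. The compact region between $\tau=0$ and $S_\delta$ is foliated by the spacelike graphs of multiples of $\tau_\delta$, and there $\Theta\ge\delta$.

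Near $S_\delta\cap\Sigma$ we fix the gauge by the coordinates \eqref{zoom} and the vectors $e_0=\Theta\pd_\tau$ and $e_3=\Theta\pd_\chi$ along $S_\delta$, with $e_A$ obtained by orthonormalizing $\pd_1,\pd_2$. By Lemma \ref{lem_gauge}, $U|_{t=0}\to\mathring U|_{t=0}$ on $Q_0$ as $\delta\to0$, uniformly in the center of the normal coordinates.

On a side with $\lambda>0$, $S_\delta$ is the level set $\Theta=\delta$. In the metric $\Theta^2g$ the gradient of $\Theta$ has square $k^2-1+O(\delta)$ there. Hence the rescaled data around any point of this side converge, uniformly, to those of the planar solution with $\kappa=0$.

Fix $\delta$ so small that Theorem \ref{decay} applies with room to spare in both situations. In the second one we use boxes with $\rho=1$ centered at points where $|x|=|\chi|/\delta\ge\rho/3$. As our $\rho$ is large, these boxes lie in $\{|x|>\rho/4\}$. By Proposition \ref{cauchy}, all compatible data sufficiently close to those at $\tau=0$ can be evolved up to $S_\delta$, and the data induced there satisfy the same smallness conditions.

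\emph{The neighborhood of the wall.} For the perturbed data choose $e_0$ and $e_3$ along the whole collar, close to the vectors above. The functions $t,x$ and the projection to $S^2$ constructed in Lemma \ref{lem_gauge} do not depend on the choice of $y$ and $e_A$. Each solution given by Theorem \ref{decay} is thus a metric on a part of
\[ N=\{(t,x):\ t\ge0,\ \pm x\le\rho_\pm+c_0e^{-t}\}\times S^2 . \]
Two of them agree over any point of $S^2$ at which $|y^i|\le\rho/2$ in both coordinate systems. To see this, transform one to the coordinates and frame of the other, which is a change independent of $t$. Then apply Proposition \ref{unique} to boxes of half-width $1+c_0e^{-t}$ in $y$ around the point. We thereby obtain a solution of \eqref{eq} on $N$.

Theorem \ref{decay} gives the form of $\gamma$ in (i). Since $\omega_{B0}(e_A)$ is close to $\delta_{AB}$, the spatial metric of the wall increases with $t$. Hence $\dot t$ is nonincreasing along its future directed causal geodesics, which are therefore complete.

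The decay in (ii) holds on $N$, in the local frames just used. Along a future directed causal curve in $N$ starting at time $t$, $x$ changes by at most $\frac12c_0e^{-t}$. The causal past of the wall thus meets the future of $S_\delta$ only in $\{|x|\le\frac12c_0e^{-t}\}$. This proves (i) and (ii).

\emph{The de Sitter regions.} Suppose $\lambda_+>0$; the other side is treated in the same way. Let $\mathcal D$ be the maximal globally hyperbolic future vacuum development of the open cap $\{x>\rho/4\}$ of $S_\delta$. Every globally hyperbolic development of an open subset of the cap embeds isometrically into $\mathcal D$ (\cite{CBG}, cf.~\cite{Ri}). This applies to the interiors of the solutions with $\kappa=0$ found above, and to
\[ N'=N\cap\{|x-\rho/2|<\rho/8+c_0e^{-t}\}. \]

The leaf $x=\rho/2$ of $N'$ is closed in $\mathcal D$. Indeed, $t$ is bounded by the time separation from the cap, which is locally bounded in $\mathcal D$. As $\mathcal D$ is simply connected, the leaf divides it into two parts. We discard $N\cap\{x>\rho/2\}$ and attach along the leaf the part $\mathcal D'$ containing the pole. The result is smooth, since $N'$ is a neighborhood of the seam. Adding the region before $S_\delta$, and removing the future boundary on sides with $\lambda\le0$, we obtain $M$.

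A causal curve in the future of $S_\delta$ either meets the retained part of $N$, or lies in one of the attached parts $\mathcal D'$. In the first case it stays in $N\cap\{|x|<5\rho/8\}$. In both cases it reaches $S_\delta$ when extended to the past, so $M$ is a development of the data.

Now let the curve be a geodesic as in (iii). In the first case it is complete by Corollary \ref{geod}. In the second case it issues from a point of $S_\delta$ with $|x|\ge\rho/2$. It then stays in the solution with $\kappa=0$ centered at that point and does not reach its faces. Again Corollary \ref{geod} applies.
\end{proof}

Two questions are left open by our result. On a side with $\lambda\le0$ we control the solution beyond the horizon, but not throughout the interior of the bubble, where for $\lambda<0$ a collapse is expected \cite{CDL}. Bubbles which expand into a non-compact Minkowski or anti-de Sitter exterior violate \eqref{closed}, and would require conditions at infinity.

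\end{document}
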